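\documentclass[12pt]{amsart}

\usepackage{amssymb, mathrsfs}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[A soft Oka principle for embeddings into Stein surfaces]{A soft Oka principle for proper holomorphic embeddings of open Riemann surfaces into arbitrary Stein surfaces}
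\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $X$ be an open Riemann surface and $Y$ be any connected Stein surface. We show that every continuous map $X \to Y$ can be deformed to a complete proper holomorphic embedding, with approximation and interpolation, if the complex structure on $X$ is allowed to vary. This extends a theorem of Ritter from $(\C^*)^2$ to all Stein surfaces. For the interior of a compact bordered Riemann surface embedded in $Y$, no change of complex structure is needed. This extends the Forstneri\v c-Wold theorem to all Stein surfaces and answers a question of Alarc\'on and Globevnik.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:introduction}

\noindent
The Forster-Bell-Narasimhan conjecture asserts that every open Riemann surface is biholomorphic to a smooth closed complex curve in $\C^2$; see \cite[\S\S9.10--9.11]{Forstneric2017} for its history. The difficulty is that double points of a curve in a complex surface survive small perturbations. Building on the work of Wold \cite{Wold2006}, Forstneri\v c and Wold \cite{ForstnericWold2009} proved that if a compact bordered Riemann surface embeds holomorphically into $\C^2$, then its interior embeds properly. They later treated infinitely connected circle domains \cite{ForstnericWold2013}.

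More is known if the complex structure may be changed. \v Cerne and Forstneri\v c \cite{CerneForstneric2002} realised every finite topological type by a properly embedded curve in $\C^2$, and Alarc\'on and L\'opez \cite{AlarconLopez2013} realised every type. Ritter \cite{Ritter2018} strengthened this to a \emph{soft Oka principle}, in the sense of Forstneri\v c and Slapar \cite{ForstnericSlapar2007}. He showed that a continuous map from an open Riemann surface into $(\C^*)^2$, $\C\times\C^*$ or $\C^2$ is homotopic, with approximation and interpolation, to a proper embedding that is holomorphic for a deformed complex structure. For targets that are domains in $\C^2$, Forstneri\v c, Globevnik and Stens\o nes \cite{FGS1996} found properly embedded discs in every pseudoconvex Runge domain. Complete properly embedded curves of arbitrary topology were constructed by Alarc\'on and Globevnik \cite{AlarconGlobevnik2017} in the ball, and by Alarc\'on and Forstneri\v c \cite{AlarconForstneric2024} in every pseudoconvex Runge domain.

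All of these constructions use a large group of automorphisms of the target, or of a manifold in which the target is Runge. In a general Stein surface, the Riemann-Hilbert method gives proper \emph{immersions} of bordered Riemann surfaces \cite{DrinovecForstneric2007}, which can be made complete \cite{AlarconForstneric2013}, but it creates double points. To our knowledge it was not known whether every Stein surface contains a properly embedded disc.

In this paper we prove the soft Oka principle for every Stein surface. We first state the result without interpolation.

\begin{theorem}
\label{thm:simplified}
Let $X$ be an open Riemann surface, $Y$ be a connected Stein surface, and $K \subset X$ be a compact $\OO(X)$-convex set. Suppose that a continuous map $f : X \to Y$ is a holomorphic embedding near $K$. Then there are a smooth isotopy of embeddings $\Phi_t : X \to X$ starting at the identity, and a continuous family of maps $f_t : \Phi_t(X) \to Y$ starting at $f$, $t \in [0,1]$, such that $f_1$ is a proper holomorphic embedding.

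The isotopy can be chosen stationary near $K$, and the maps $f_t$ can be chosen to be holomorphic embeddings near $K$ that are as close to $f$ on $K$ as desired.
\end{theorem}

The full statement is Theorem~\ref{thm:main}. It includes interpolation on a discrete set, and it makes $f_1$ \emph{complete} with respect to any given Riemannian metric on $Y$, meaning that the pull-back metric is complete. Passing to the complex structures pulled back by $\Phi_t$ and to the maps $f_t \circ \Phi_t$, we obtain the following consequence.

\begin{corollary}
\label{cor:soft}
Let $X$ be an open Riemann surface and $Y$ be a connected Stein surface with a Riemannian metric. Every continuous map $X \to Y$ is homotopic to a complete proper embedding that is holomorphic with respect to a smooth deformation of the complex structure on $X$.
\end{corollary}

The deformation cannot be omitted, as $X = \C$ and $Y$ the ball show. Our second result gives a large class of cases in which it is not needed. The terminology is explained in Definition~\ref{def:embedding}.

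\begin{theorem}
\label{thm:fixedstructure}
Let $Y$ be a connected Stein surface with a Riemannian metric, and $f : M \to Y$ be an embedding of a compact bordered Riemann surface. Let $(D_i)$ be an at most countable, possibly empty, family of pairwise disjoint closed discs in $\mathring M$ with real analytic boundaries, such that $X = \mathring M \setminus \bigcup_i D_i$ is open. Then $f\rvert_X$ can be approximated, uniformly on compact sets, by complete proper holomorphic embeddings $X \to Y$ that are homotopic to $f\rvert_X$ and agree with $f$ on a given finite subset of $X$.
\end{theorem}

Every compact subset of $\C^2$ can be scaled into a chart of $Y$, so the theorem has the following corollary.

\begin{corollary}
\label{cor:everystein}
Let $X$ be either the interior of a compact bordered Riemann surface that embeds into $\C^2$, or a domain in the Riemann sphere whose complement is non-empty and has only closed round discs as components. Then $X$ admits a complete proper holomorphic embedding into every Stein surface, for every Riemannian metric on that surface.
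\end{corollary}

Taking the target to be the ball answers \cite[Problem~1.5]{AlarconGlobevnik2017}, restated in \cite{AlarconForstneric2024}, which asks whether such bordered surfaces admit complete bounded embeddings into $\C^2$. We also record an Oka principle with no deformation of the complex structure. Its analogue for $\C\times\C^*$ is due to Ritter \cite{Ritter2013}.

\begin{corollary}
\label{cor:torus}
Let $X \subset \C$ be a bounded finitely connected domain without isolated boundary points. Every continuous map $X \to (\C^*)^2$ is homotopic to a proper holomorphic embedding.
\end{corollary}

One would like to have Corollary~\ref{cor:torus} for every open Riemann surface. A null-homotopic proper embedding into $(\C^*)^2$ lifts to a proper embedding into $\C^2$, so that statement contains the Forster-Bell-Narasimhan conjecture. We neither prove nor disprove it. Our method avoids creating double points, but it does not remove existing ones.

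The paper is organised as follows. Section~\ref{sec:techniques} contains the main new step, Proposition~\ref{prop:discs}. Along a boundary arc of an embedded curve we find pairwise disjoint discs that are properly embedded in a coordinate ball and meet the curve only at their centres. The proof uses an automorphism of $\C^*\times\C$ to move a set that is not polynomially convex, an idea taken from Wold's construction of a non-Runge Fatou-Bieberbach domain \cite{Wold2008}. The auxiliary arcs that we attach to the boundary, and the use of Stolzenberg's theorem, are suggested by \cite{ForstnericWold2009,AlarconForstneric2024}.

In Section~\ref{sec:pushing} we use these discs in a version of the Riemann-Hilbert method of \cite{ForstnericGlobevnik1992,DrinovecForstneric2007} that preserves injectivity. The discs need not depend continuously on their centres, so an additional argument in one variable is required. We then prove Theorem~\ref{thm:fixedstructure}, obtaining completeness from the labyrinths of \cite{Globevnik2015,AGL2019}. In Section~\ref{sec:main} we prove the main theorem by a topological induction modelled on \cite{AlarconLopez2013,Ritter2018}.

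\section{Embedding techniques for Stein surfaces}
\label{sec:techniques}

\noindent
Throughout, $Y$ is a connected Stein surface, realised as a closed submanifold of some $\C^n$. We write $d$ for the Euclidean distance, $\varpi$ for a holomorphic retraction of a neighbourhood of $Y$ onto $Y$, and $Y_r = \{y \in Y : \lvert y\rvert \le r\}$ for $r \in \R$. For standard facts on Stein manifolds we refer to \cite{Forstneric2017}. In particular, if $L \subset Y$ is compact and $\OO(Y)$-convex and $L' \subset Y\setminus L$ is compact, then there is a smooth strictly plurisubharmonic exhaustion of $Y$ that is negative on $L$ and positive on $L'$.

\begin{definition}
\label{def:embedding}
A \emph{compact bordered Riemann surface} $M$ is a compact, not necessarily connected, domain with real analytic boundary $bM$ in an open Riemann surface. Its interior is denoted $\mathring M$. An \emph{embedding} of $M$ is an injective holomorphic immersion defined on a neighbourhood of $M$.
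\end{definition}

This is no restriction. An abstract compact bordered surface is such a domain in its punctured double, and a $\CC^1$ embedding that is holomorphic in the interior can be approximated by embeddings in our sense, by Mergelyan's theorem.

\begin{definition}
\label{def:deformation}
Let $f : M \to Y$ be an embedding, $P \subset M$ be compact, and $Z \subset P$ be finite. An \emph{$\epsilon$-deformation of $f$ relative to $(P,Z)$} is a homotopy of continuous maps $f_t$ from a neighbourhood of $M$ into $Y$, such that $f_0 = f$, $f_1$ is an embedding of $M$, and every $f_t$ is holomorphic on a fixed neighbourhood of $P$, is $\epsilon$-close to $f$ on $P$, and equals $f$ on $Z$. We say that $f$ \emph{can be deformed relative to $(P,Z)$} to an embedding with a given property if this is possible for every $\epsilon > 0$.
\end{definition}

Such deformations can be concatenated. If an embedding $g$ is close to $f$ on $M$ and equals $f$ on $Z$, then $\varpi((1-t)f + tg)$ is a deformation relative to $(M,Z)$.

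We use the following known results.

\begin{enumerate}[(A)]
\item (Mergelyan; apply \cite[Theorem~16]{FFW2020} in $\C^n$ and compose with $\varpi$.) Let $\Gamma$ be a finite union of disjoint smooth compact arcs that meet $M$ only at endpoints, transversely. An injective immersion $M \cup \Gamma \to Y$ that is holomorphic near $M$ and smooth on $\Gamma$ can be approximated in $\CC^1(M\cup\Gamma)$, with interpolation on a finite set, by injective holomorphic immersions of neighbourhoods of $M \cup \Gamma$.
\item (Stolzenberg \cite{Stolzenberg1966}.) If $C \subset \C^2$ is compact and polynomially convex and $\Gamma$ is a finite union of smooth compact curves, then $\widehat{C\cup\Gamma}\setminus(C\cup\Gamma)$ is empty or a purely 1-dimensional analytic subset of $\C^2\setminus(C\cup\Gamma)$.
\item (Thullen, Remmert and Stein \cite{RemmertStein1953}.) Let $A$ be a connected closed smooth complex curve in an open set $U \subset \C^2$, and $V$ be a purely 1-dimensional analytic subset of $U \setminus A$. If $\overline V$ is analytic near one point of $A$, then $\overline V \cap U$ is analytic in $U$.
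\item (Kallin; see \cite[\S1.6]{Stout2007}.) Let $W$ be a Stein manifold. If a function in $\OO(W)$ maps two compact $\OO(W)$-convex sets into disjoint closed discs, then their union is $\OO(W)$-convex.
\item (The Anders\'en-Lempert theorem for $W = \C^*\times\C$; see \cite{Varolin2001} and \cite[Appendix]{Ritter2013}.) Let $\phi_t$, $t\in[0,1]$, be a $\CC^1$-isotopy of injective holomorphic maps from a neighbourhood of a compact set $K \subset W$ into $W$, starting at the inclusion. If every $\phi_t(K)$ is $\OO(W)$-convex, then $\phi_1$ is a uniform limit on $K$ of automorphisms of $W$.
\end{enumerate}

We now fix a holomorphic chart of $Y$, identify it with an open subset of $\C^2$, and let $B \subset B' \subset E$ be concentric closed balls in the chart, of strictly increasing radii. Polynomial convexity of subsets of the chart refers to this $\C^2$.

\begin{lemma}
\label{lem:hull}
Let $f : R \to Y$ be an injective holomorphic immersion of a Riemann surface, $C \subset E$ be a compact polynomially convex set, and $\Sigma \subset R$ be a compact domain with piecewise smooth boundary such that $f(\Sigma) \subset E$. Suppose that every component of $R \setminus (\Sigma \cup f^{-1}(C))$ whose closure meets $\Sigma \setminus f^{-1}(C)$ contains a point mapped outside $E$. Then $C \cup f(\Sigma)$ is polynomially convex.
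\end{lemma}

\begin{proof}
Let $\Gamma = f(b\Sigma)$ and let $H \subset E$ be the polynomial hull of $C \cup \Gamma$. By the maximum principle, $H$ is also the hull of $C\cup f(\Sigma)$. By (B), $V = H \setminus (C\cup\Gamma)$ is an analytic curve in $\C^2\setminus(C\cup\Gamma)$. The closed subcurve $f(\mathring\Sigma)\setminus C$ is a union of irreducible components of $V$. Let $V'$ be the union of the other components. We must show that $V'$ is empty.

By the identity theorem, the set of points of $R \setminus (\Sigma \cup f^{-1}(C))$ that have a neighbourhood mapped into $V$ is both open and closed in $R \setminus (\Sigma \cup f^{-1}(C))$. It therefore misses every component containing a point mapped outside $E$.

Let $p = f(x) \in \Gamma\setminus C$. Choose a neighbourhood $U \subset \C^2 \setminus C$ of $p$ in which the image $A$ of a small disc about $x$ is closed and contains $\Gamma \cap U$. The curve $V'$ contains no open piece of $A$. For pieces in $f(\mathring\Sigma)$ this follows from the definition of $V'$, and for pieces outside $f(\Sigma)$ it follows from the previous paragraph. Hence $V' \setminus A$ is dense in $V'$, and its closure is analytic near every point of $A\setminus\Gamma$. By (C), $\overline{V'}$ is analytic near $p$.

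Thus $\overline{V'}\setminus C$ is a bounded closed analytic curve in $\C^2\setminus C$. By the maximum principle it lies in $\widehat C = C$, so it is empty.
\end{proof}

Given a compact arc $\alpha \subset bM$, we always identify a neighbourhood of $\alpha$ with an open subset of $\C$, with coordinate $x$, in such a way that $\alpha = [-1,1]$ and $M$ is given by $\Im x \ge 0$.

\begin{proposition}
\label{prop:discs}
Let $C \subset B'$ be a compact polynomially convex set, and $f : M \to Y$ be an embedding with $f(bM) \cap C = \varnothing$. Let $\alpha \subset bM$ be a compact arc with $f(\alpha) \subset \mathring B'$, and $Z \subset M$ be finite. Then $f$ can be deformed relative to $(M,Z)$ to an embedding, again denoted $f$, for which there are an open set $\UU \subset \C^2$ containing $\alpha\times\{0\}$ and an injective holomorphic map
\[ T : \UU \to \mathring B' \setminus C, \qquad T(x,0) = f(x) \text{ for $x$ near $\alpha$}, \]
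with the following properties. For $s \in \alpha$, let $O_s$ be the component of $\{\zeta : (s,\zeta)\in\UU\}$ containing $0$.
\begin{enumerate}
\item $O_s$ is simply connected, and $T(s,\cdot) : O_s \to \mathring B'$ is proper.
\item $T(s,\zeta) \notin f(M)$ for all $\zeta \in O_s\setminus\{0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: polynomial convexity.} Attach an arc to each component of $bM$, one of them at a point of $\alpha$. The complement of $C$ in a ball slightly larger than $E$ is connected. We can therefore extend $f$ over the arcs so that their images avoid $C$ and their free ends are mapped outside $E$. In general position the extension is an injective immersion. By (A), after a deformation relative to $(M,Z)$, we may assume that $f$ is an injective holomorphic immersion near the union of $M$ and the arcs.

Let $M^+$ be a thin regular neighbourhood of this union, and let $R$ be a slightly larger open neighbourhood such that $R \setminus M^+$ consists of annuli. If these are thin enough, then $f$ is an injective immersion near the compact set $\overline R$, the set $f(\overline R \setminus \mathring M)$ misses $C$, and each annulus contains a point mapped outside $E$. Change the radius of $E$ slightly so that $bE$ is transverse to $f$ and to $f\rvert_{bM^+}$. Lemma~\ref{lem:hull}, applied to $\Sigma = M^+\cap f^{-1}(E)$, shows that $C \cup (f(M^+)\cap E)$ is polynomially convex. Hence so is
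\[ L = C \cup (f(M^+) \cap B'). \]

Choose a Stein Runge neighbourhood $U$ of $C \cup (f(M^+)\cap E)$ that lies in the chart and misses $f(bR)$. Then $f(R)\cap U$ is a closed submanifold of $U$. Its conormal bundle is trivial, so by Cartan's Theorem~B there is $w \in \OO(U)$ vanishing on $f(R)\cap U$, with $dw \neq 0$ there.

\emph{Step 2: a family of small discs.} Follow the arc attached at $\alpha$ to a point $e$ with $f(e) \in \mathring E\setminus B'$, before its image first leaves $\mathring E$. Choose a complex line $\Lambda = \{z = 0\}$ through $f(e)$ that misses $B'$ and is transverse to the curve at $f(e)$. Here $z$ is an affine function. Put $W = \C^2\setminus\Lambda \cong \C^*\times\C$.

Join $\alpha$ to $e$ by an arc that is close to the attached one and avoids the other zeros of $z\circ f$. Let $\Omega \subset \mathring M^+$ be a closed disc with real analytic boundary which is a thin neighbourhood of the union of $\alpha$ and this arc. Then $f(\Omega) \subset \mathring E\setminus C$, and $z\circ f$ has exactly one zero on $\Omega$, a simple one at $e$. Only one component of $R\setminus(\Omega\cup f^{-1}(C))$ is adjacent to $\Omega$, and it contains the free end of the attached arc. By Lemma~\ref{lem:hull}, $C \cup f(\Omega)$ is polynomially convex.

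Let $\xi$ map $\Omega$ conformally onto the closed unit disc, with $\xi(e) = 0$. Extend the zero-free function $\xi/(z\circ f)$ from the curve to a zero-free holomorphic function $h$ near $f(\Omega)$, and extend $\xi$ by $\xi = zh$. Then $(\xi,w)$ are coordinates near $f(\Omega)$ in which the curve is $\{w=0\}$ and $\Lambda$ is $\{\xi=0\}$. For small $\epsilon > 0$, the bidisc
\[ \BB = \{\lvert\xi\rvert \le 1,\ \lvert w\rvert \le 2\epsilon\} \subset U \]
misses $C$, and both $\BB$ and $C\cup\BB$ are polynomially convex. Indeed, $C\cup f(\Omega)$ has a Stein Runge neighbourhood that is the disjoint union of a neighbourhood of $C$ and a subset of the coordinate domain. For small $\epsilon$ the bidisc is a holomorphically convex compact subset of the latter.

Fix such an $\epsilon$, and fix $r < 1$ with $\lvert\xi\rvert < r$ on $\alpha$. Put $\eta = \xi - w/\epsilon$, and let $\sigma(\xi,\eta)$ denote the point with coordinates $(\xi,\eta)$. The discs
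\[ \Delta_c = \{\sigma(\xi,c) : \lvert\xi\rvert\le1\} \subset \BB, \qquad \lvert c\rvert \le r, \]
are pairwise disjoint. The disc $\Delta_c$ meets $f(M^+)$ only where $\xi = c$, and meets $\Lambda$ only where $\xi=0$. The boundaries of these discs fill a solid torus $Q_1$. Its image under the contraction $(\xi,w)\mapsto(\lambda\xi,\lambda w)$, $0<\lambda\le1$, is
\[ Q_\lambda = \{\lvert\xi\rvert = \lambda,\ \lvert v - 1\rvert\le r\}, \qquad \text{where } v = \frac{w}{\epsilon\xi}. \]
Since $f(e)\notin B'$, we can choose $\lambda_0 > 0$ with $Q_{\lambda_0}\cap B' = \varnothing$.

\emph{Step 3: moving $Q_1$ out of the ball.} Each $Q_\lambda$ is $\OO(W)$-convex. To see this, note first that its hull lies in $\BB$. Within $\BB\setminus\Lambda$ it is cut out by bounds on the moduli of $\xi$, $1/\xi$ and $v-1$. Each of these is a function holomorphic near $\BB$ divided by $z$, so by the Oka-Weil theorem it is a locally uniform limit on $\BB\setminus\Lambda$ of functions in $\OO(W)$.

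Let $\delta = (1-r)/3$. Choose a polynomial $\chi$ close to $1/h$ on $\BB$ and close to $0$ on $C$. The function $w\chi/(\epsilon z)$ equals $v\chi h$ on $\BB\setminus\Lambda$, is small on $C$, and vanishes on $f(M^+)\cap B'$. Replacing $w$ by a polynomial close to it on $L\cup\BB \subset U$, we obtain $F\in\OO(W)$ with
\[ \lvert F\rvert < \delta \text{ on } L, \qquad \lvert F-1\rvert < r+\delta \text{ on } Q_\lambda \text{ for } \lambda_0\le\lambda\le1. \]
Let $L'\subset W$ be a compact polynomially convex neighbourhood of $L$ on which $\lvert F\rvert<\delta$. For $\lambda_0\le\lambda\le1$ the sets $L'$ and $Q_\lambda$ are disjoint, and their union is $\OO(W)$-convex by (D).

Apply (E) to the isotopy that is the identity near $L'$ and the contraction near $Q_1$. We obtain $\Xi\in\Aut(W)$ that is as close to the identity on $L'$ as we wish and satisfies $\Xi(Q_1)\cap B' = \varnothing$. The inverse $\Psi = \Xi^{-1}$ is then as close to the identity as we wish on a fixed neighbourhood of $L$.

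\emph{Step 4: the map $T$.} Before choosing $\Xi$, fix a neighbourhood $G$ of $\alpha$ with $\overline G\subset\mathring\Omega$, $f(\overline G)\subset\mathring B'$, and $\lvert\xi\rvert<r$ on $\overline G$. The functions $\xi_1 = \xi\circ\Psi\circ f$ and $\eta_1 = \eta\circ\Psi\circ f$ are both close to $\xi$ near $\overline G$. The compact set $C\cup(f(M\setminus G)\cap B') \subset L$ misses the discs $\Delta_{\xi(s)}$, $s\in\alpha$. So if $\Psi$ is close enough to the identity, the following hold.
\begin{itemize}
\item $\eta_1$ is injective on $G$, and $\lvert\xi_1\rvert, \lvert\eta_1\rvert<r$ there.
\item $\Psi(C)\cap\BB=\varnothing$.
\item $\Psi(f(M\setminus G)\cap B')$ misses $\Delta_{\eta_1(s)}$ for all $s\in\alpha$.
\end{itemize}
Define
\[ T(x,\zeta) = \Xi\bigl(\sigma(\xi_1(x)+\zeta,\ \eta_1(x))\bigr) \]
on the set $\UU$ of all $(x,\zeta)\in G\times\C$ for which $0<\lvert\xi_1(x)+\zeta\rvert<1$ and the right-hand side lies in $\mathring B'$. Then $T$ is injective, avoids $C$, and satisfies $T(x,0)=f(x)$. If $T(s,\zeta)=f(y)$ with $s \in \alpha$ and $y\in M$, then $y\in G$ by the third item. Hence $\eta_1(y)=\eta_1(s)$, so $y=s$ and $\zeta=0$. This proves (2).

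Fix $s\in\alpha$ and put $c=\eta_1(s)$. The compact set $\Psi(B')\subset W$ misses $\Lambda$ and $Q_1$. Its intersection with $\Delta_c$ is therefore a compact subset of $\{0<\lvert\xi\rvert<1\}$, and so $T(s,\cdot) : O_s \to \mathring B'$ is proper.

Finally, a Jordan curve in $O_s$ corresponds to a Jordan curve $\gamma \subset \Delta_c\cap\Psi(\mathring B')$. As $\Psi(\mathring B')$ is a simply connected subset of $W$, the function $z$ has winding number zero along $\gamma$, and hence so does $\xi=zh$. Thus $\gamma$ bounds a disc in $\Delta_c\setminus\Lambda$. By the maximum principle, $\Xi$ maps this disc into $\mathring B'$. It follows that $O_s$ is simply connected.
\end{proof}

\section{Moving the boundary of an embedding with control over the image}
\label{sec:pushing}

\noindent
We now move the arc $\alpha$ out of $B$ by sliding it along the discs of Proposition~\ref{prop:discs}. The usual Riemann-Hilbert method does not apply directly, because the domains $O_s$ may jump as $s$ varies. The next lemma replaces it. We write $\HH$ for the closed upper half-plane.

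\begin{lemma}
\label{lem:section}
In the situation of Proposition~\ref{prop:discs}, there are compact sets $\KK_1\subset\KK\subset\bigcup_{s\in\alpha}\{s\}\times O_s$ and a sequence of functions $u_N$ with the following properties.
\begin{enumerate}
\item $u_N$ is holomorphic outside a compact segment $I_N\subset\C\setminus\HH$. As $N \to \infty$, we have $I_N\to\alpha$, and $u_N\to0$ uniformly outside every neighbourhood of $\alpha$.
\item The distance from $(x,u_N(x))$ to $\KK\cup(\C\times\{0\})$ tends to $0$, uniformly for $x\in\HH$.
\item The distance from $(x,u_N(x))$ to $\KK_1\cup((\R\setminus\alpha)\times\{0\})$ tends to $0$, uniformly for $x\in\R$.
\item $T$ maps the part of $\KK_1$ over some open subarc of $\alpha$ outside $B$. If $f(\pm1)\notin B$, then $T(\KK_1)\cap B=\varnothing$ and $(\pm1,0)\in\KK_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parametrise $\alpha$ by $s=-\cos\tau$, $\tau\in[0,\pi]$, and use $\tau$ in place of $s$ as an index. Let $O'_\tau=\{\zeta\in O_\tau : T(s,\zeta)\notin B\}$. Its complement in $O_\tau$ is compact, and by the maximum principle none of its components is relatively compact in $O_\tau$. Since $O_\tau$ is simply connected, $O'_\tau$ is connected and contains a loop winding once about $0$. This loop also lies in $O'_{\tau'}$ for all $\tau'$ near $\tau$.

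We can therefore choose $0=\tau_0<\dots<\tau_m=\pi$ and based loops $\gamma_1,\dots,\gamma_m$, each winding once about $0$, with $\gamma_j\subset O'_\tau\setminus\{0\}$ for $\tau\in[\tau_{j-1},\tau_j]$. For $0<j<m$, join the base points of $\gamma_j$ and $\gamma_{j+1}$ by a path $\beta_j$ in $O'_{\tau_j}\setminus\{0\}$. Let $\beta_0$ be a path in $O_{\tau_0}$ from $0$ to the base point of $\gamma_1$ that begins along the positive real axis and does not return to $0$. Choose $\beta_m$ in $O_{\tau_m}$ similarly, running from the base point of $\gamma_m$ to $0$. If $f(\pm1)\notin B$, take these two paths in $O'_{\tau_0}$ and $O'_{\tau_m}$. We may assume that all paths are piecewise linear in $\log\zeta$. Put
\[ \KK_1=\bigcup_{j=1}^m [\tau_{j-1},\tau_j]\times\gamma_j \ \cup\ \bigcup_{j=0}^m\{\tau_j\}\times\beta_j . \]
Then (4) holds. Let $\KK$ be obtained by adding to each fibre of $\KK_1$ the bounded components of its complement. The set $\KK$ is compact. Its fibre $\KK_\tau$ contains $0$, has connected complement, and lies in $O_\tau$ because $O_\tau$ is simply connected.

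For large $N$, lift the path $\beta_0\gamma_1^{n_1}\beta_1\cdots\gamma_m^{n_m}\beta_m$ through the map $\theta\mapsto\zeta=e^{2iN\theta}$, so that the lift begins by descending from infinity along the line $\Re\theta=0$. Each turn around a loop $\gamma_j$ adds $\pi/N$ to $\theta$. We can choose $n_j=N(\tau_j-\tau_{j-1})/\pi+O(1)$ so that the lift ends by ascending to infinity along $\Re\theta=\pi$. Between these two rays, the lift follows the segment $[0,\pi]$ with error $O(1/N)$, as a parametrised path.

Erase the loops of this polygonal path. The result is a Jordan curve $\Gamma_N$ through $\infty$ in the Riemann sphere. The erased loops have diameter $O(1/N)$, so suitable parametrisations of $\Gamma_N$ converge uniformly to a parametrisation of the boundary of
\[ \Pi=\{0<\Re\theta<\pi,\ \Im\theta>0\}. \]
By construction,
\begin{equation}
\label{eq:boundary}
\theta\in\Gamma_N\setminus\{\infty\}\ \Longrightarrow\ (\tau,e^{2iN\theta})\in\KK_1\ \text{ for some } \tau=\Re\theta+O(1/N).
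\end{equation}
Let $\Pi_N$ be the component of the complement of $\Gamma_N$ that contains $\pi/2+i$.

We claim that if, along a subsequence, $\theta_N\in\overline\Pi_N \setminus\{\infty\}$, $\Re\theta_N\to\tau$, and $e^{2iN\theta_N}\to\zeta\in\C\cup\{\infty\}$, then $\zeta\in\KK_\tau$. Suppose not. Then the points $e^{2iN\theta_N}$ can be joined to $\infty$ by paths that stay a fixed distance from $\KK_\tau$ and along which the argument has uniformly bounded variation. The lift of such a path starting at $\theta_N$ has real part $\Re\theta_N+O(1/N)$ and imaginary part tending to $-\infty$. By \eqref{eq:boundary} and the compactness of $\KK_1$, it misses $\Gamma_N$ for large $N$. Thus $\theta_N\notin\overline\Pi_N$, a contradiction.

The map $\psi(x)=\arccos(-x)$ takes $\HH$ conformally onto $\overline\Pi$, takes $\alpha$ onto $[0,\pi]$, and fixes $\infty$. Let $\psi_N:\HH\to\overline\Pi_N$ be the conformal map with $\psi_N(i)=\psi(i)$ and $\psi_N(\infty)=\infty$. Rad\'o's theorem \cite[Theorem~2.11]{Pommerenke1992} states that uniform convergence of parametrised Jordan curves implies uniform convergence, up to the boundary, of their normalised Riemann maps. Hence $\psi_N\to\psi$ uniformly on $\HH$ in the spherical metric. Define
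\[ u_N=e^{2iN\psi_N}. \]

Outside any neighbourhood of $\alpha$ in $\HH$, the function $\Im\psi$ has a positive lower bound, so $u_N\to0$ uniformly there. For large $N$, the real points of this region are sent by $\psi_N$ to the two vertical rays, so $u_N$ is real at these points. By Schwarz reflection, $u_N$ extends holomorphically to the complement of a real segment that tends to $\alpha$, and it tends to zero outside every neighbourhood of $\alpha$.

If $x_N\in\HH$ tends to a point $-\cos\tau$ of $\alpha$, then $\psi_N(x_N)\to\tau$. So (2) follows from the claim. Since $\psi_N(\R)\subset\Gamma_N$, (3) follows in the same way from \eqref{eq:boundary}. Finally, replace $u_N(x)$ by $u_N(x+i\delta_N)$ with $\delta_N>0$ sufficiently small. This gives (1) and preserves (2) and (3).
\end{proof}

\begin{lemma}
\label{lem:localpush}
Let $C$, $f$ and $\alpha$ satisfy the hypotheses of Proposition~\ref{prop:discs}. Let $P\subset M\setminus\alpha$ be compact, $Z\subset P$ be finite, and $J\subset bM$ be a compact set with $f(J)\cap B=\varnothing$. For every $\epsilon>0$ there is an $\epsilon$-deformation of $f$ relative to $(P,Z)$ to an embedding $g$ with the following properties.
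\begin{enumerate}
\item For each $x\in M$, either $d(g(x),f(x))<\epsilon$ or $g(x)\in\mathring B'\setminus C$.
\item $g(\alpha)\not\subset B$.
\item If $f$ maps both endpoints of $\alpha$ outside $B$, then $g(\alpha\cup J)\cap B=\varnothing$.
\end{enumerate}
\end{lemma}

\begin{proof}
After an arbitrarily small deformation we may assume that the conclusions of Proposition~\ref{prop:discs} hold for $f$. Choose convex neighbourhoods $G_0\Subset G_1\Subset G_2\Subset G$ of $\alpha$ in $\C$, so small that $\overline G\cap P=\varnothing$, $\overline G\times\{0\}\subset\UU$, and $T(x,0)=f(x)$ near $\overline G$. Let $R$ be a relatively compact neighbourhood of $M\cup\overline G$ such that $f$ is an injective holomorphic immersion near $\overline R$. We glue $T(x,u_N(x))$ to $f$ over the annulus $G\setminus\overline G_0$, following the gluing method of \cite{DrinovecForstneric2007}.

Choose a holomorphic frame $V_1,V_2$ of $f^*TY$ near $\overline R$, and for small $t\in\C^2$ put
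\begin{equation}
\label{eq:spray}
S(x,t)=\varpi\bigl(f(x)+t_1V_1(x)+t_2V_2(x)\bigr).
\end{equation}
For $x$ near $\overline G$ we can write $S(x,t)=T((x,0)+\lambda(x,t))$, where $\lambda$ is holomorphic, $\lambda(x,0)=0$, and $\partial_t\lambda(x,0)$ is invertible.

Consider the Banach space of pairs $(\mu,\nu)$ of bounded holomorphic maps $\mu:R\setminus\overline G_0\to\C^2$ and $\nu:G\to\C^2$, with $\mu\rvert_Z=0$. The map
\[ (\mu,\nu)\mapsto\lambda(\cdot,\mu)-\lambda(\cdot,\nu) \]
is holomorphic near the origin, with values in the space of bounded holomorphic maps $G\setminus\overline G_0\to\C^2$. Its differential at the origin is $(\mu,\nu)\mapsto\partial_t\lambda(\cdot,0)(\mu-\nu)$. This differential is surjective: solve the additive Cousin problem on a neighbourhood of $\overline R$, and subtract a global holomorphic map from both parts to correct the values on $Z$. The map is therefore open at the origin. Since $u_N\to0$ uniformly on $G\setminus\overline G_0$, there are pairs $(\mu_N,\nu_N)\to0$ with
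\[ \lambda(x,\mu_N(x))=(0,u_N(x))+\lambda(x,\nu_N(x)),\qquad x\in G\setminus\overline G_0. \]
By Lemma~\ref{lem:section}(1) and (2), for large $N$ the formula
\[
g_N(x)=\begin{cases}
S(x,\mu_N(x)) & \text{for } x\in R\setminus\overline G_0,\\
T\bigl((x,u_N(x))+\lambda(x,\nu_N(x))\bigr) & \text{for } x\in G \text{ near } M
\end{cases}
\]
defines a holomorphic map near $M$. It equals $f$ on $Z$, tends to $f$ uniformly on $R\setminus\overline G_0$, and maps $M\cap G$ into $\mathring B'\setminus C$.

We check that $g_N$ is an embedding for large $N$. On $M\setminus G_1$ it is $\CC^1$-close to $f$, so it is an injective immersion there. On $M\cap G_2$, the first component of the argument of $T$ is $\CC^1$-close to $x$. Since $G_2$ is convex and $T$ is an injective holomorphic map, $g_N$ is an injective immersion there too. It remains to separate $g_N(M\cap G_1)$ from $g_N(M\setminus G_2)$. For large $N$ these sets lie in arbitrarily small neighbourhoods of the compact sets
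\[ T(\KK)\cup f(M\cap\overline G_1)\qquad\text{and}\qquad f(M\setminus G_2), \]
respectively, and these are disjoint by Proposition~\ref{prop:discs}(2).

Let $g=g_N$ for large $N$. Then (1) holds, and (2) and (3) follow from Lemma~\ref{lem:section}(3) and (4). To obtain the homotopy, let $\kappa$ be a cutoff function supported in $G$ and equal to $1$ near $\overline G_1$. The small homotopy $\varpi(f+t(1-\kappa)(g-f))$ ends at a map that equals $g$ outside the support of $\kappa$. This map and $g$ both send $M\cap G$ into the convex set $\mathring B'$, so we finish with the linear homotopy in the chart.
\end{proof}

The next result is the global form of Lemma~\ref{lem:localpush}. Note that the complex structure on $M$ does not change.

\begin{proposition}
\label{prop:push}
Let $\rho$ be a smooth strictly plurisubharmonic exhaustion of $Y$, let $c>0$, and let $f:M\to Y$ be an embedding with $\rho\circ f>0$ on $bM$. Let $\Gamma$ be the union of those components of $bM$ on which $\min\rho\circ f\le c$. Let $P\subset M\setminus\Gamma$ be a compact set such that $\rho\circ f>0$ on $\overline{M\setminus P}$, and let $Z\subset P$ be finite. Then $f$ can be deformed relative to $(P,Z)$ to an embedding $g$ with
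\[ \rho\circ g>c\ \text{ on } bM,\qquad \rho\circ g>0\ \text{ on }\overline{M\setminus P}. \]
\end{proposition}

\begin{proof}
Cover $\{0\le\rho\le c\}$ by the interiors of finitely many coordinate balls $B_1,\dots,B_l$, each contained in larger concentric balls $B'_k\subset E_k$ in its chart. Choose smooth functions $\chi_k\ge0$ supported in $B_k$, with $\sum\chi_k\ge1$ on $\{0\le\rho\le c\}$. Fix $\delta>0$ so small that all the functions $\rho_k=\rho-\delta(\chi_1+\dots+\chi_k)$ are plurisubharmonic.

Suppose that $\rho\circ f>t$ on $bM$, where $0\le t<c$. It suffices to deform $f$ so that $\rho\circ f>\min\{t+\delta,c\}$ on $bM$, preserving the positivity on $\overline{M\setminus P}$. Since $\delta$ does not depend on $t$ or $f$, finitely many repetitions then complete the proof. Put $A_k=\{\rho\le c,\ \rho_k\le t\}$. Then
\[ A_0=\{\rho\le t\},\qquad A_{k-1}\subset A_k\subset A_{k-1}\cup B_k,\qquad A_l\supset\{\rho\le\min\{t+\delta,c\}\}. \]
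Assuming that $f(bM)$ misses $A_{k-1}$, we arrange that it misses $A_k$.

The set $C=A_{k-1}\cap B'_k$ is polynomially convex, being cut out of a closed ball by plurisubharmonic functions defined near that ball. We apply Lemma~\ref{lem:localpush} finitely many times, with this $C$ and with arcs in $\Gamma$. By part (1) of the lemma, each application preserves the conditions that $f(bM)$ misses $A_{k-1}$ and that $\rho\circ f>0$ on $\overline{M\setminus P}$. We always add $bM\setminus\Gamma$ to the set on which we approximate, so its image stays in $\{\rho>c\}$.

First, for each component of $\Gamma$ that is mapped entirely into $B_k$, we use part (2) to move one of its points outside $B_k$. Now no component of $\Gamma$ is mapped into $B_k$. Hence $\Gamma\cap f^{-1}(B_k)$ is covered by finitely many disjoint compact arcs that are mapped into $\mathring B'_k$ and whose endpoints are mapped outside $B_k$. We apply part (3) to these arcs in turn. Each time we approximate on the arcs not yet treated, and take for $J$ the closure of the complement in $\Gamma$ of the current arc and the untreated arcs. At the end $f(\Gamma)$ misses $A_{k-1}\cup B_k$, so $f(bM)$ misses $A_k$.
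\end{proof}

Fix a Riemannian metric $\mathfrak g$ on $Y$. To obtain completeness we make our curves avoid the following sets.

\begin{lemma}
\label{lem:labyrinth}
Given $0<a<b$, there is a compact set $\LL\subset Y\cap\{a<\lvert y\rvert<b\}$ such that $Y_r\cup\LL$ is $\OO(Y)$-convex for all $r\le a$, and every path in $Y\setminus\LL$ from $\{\lvert y\rvert=a\}$ to $\{\lvert y\rvert=b\}$ has $\mathfrak g$-length at least $1$.
\end{lemma}

\begin{proof}
By \cite[Lemma~2.4]{AGL2019}, for every $\ell>0$ the shell $\{a<\lvert y\rvert<b\}\subset\C^n$ contains finitely many closed balls in real hyperplanes, such that every path crossing the shell and avoiding them has Euclidean length at least $\ell$. When ordered by distance from the origin, each of these balls is separated by a real hyperplane from the preceding ones and from $\{\lvert y\rvert\le a\}$. By (D), their union with $\{\lvert y\rvert\le r\}$ is polynomially convex for $r\le a$. The metric $\mathfrak g$ is comparable to the Euclidean metric on $Y_b$, so it suffices to take $\ell$ large and intersect with $Y$.
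\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixedstructure}]
Call a surface \emph{admissible} if it is obtained from $M$ by removing the interiors of finitely many of the discs $D_i$. Let $Z\subset X$ be the given finite set.

\emph{Claim.} Let $g$ be an embedding of an admissible surface $M'$, let $K\subset X$ be a compact set containing $Z$, and let $\rho$ be a smooth strictly plurisubharmonic exhaustion of $Y$ with $\rho\circ g>0$ on $M'\setminus\mathring K$. Given $c>0$, the restriction of $g$ to some admissible $M''\subset M'$ has an arbitrarily small deformation relative to $(K,Z)$ to an embedding $g'$ with $\rho\circ g'>0$ on $M''\setminus\mathring K$ and $\rho\circ g'>c$ on $M''\setminus X$. Here $M''$ may depend on the size of the deformation.

By Proposition~\ref{prop:push} we may assume that $\rho\circ g>c$ on $bM'$. This proves the claim when there are no discs. In general, the components of the compact set $M\setminus X$ are the components of $bM$ and the discs $D_i$, since by Sierpi\'nski's theorem a continuum is not a non-trivial countable disjoint union of closed sets. With the quotient topology they form a countable compact Hausdorff space, so each has a Cantor-Bendixson rank.

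Call a disc $D_i\subset M'$ \emph{bad} if $\min_{D_i}\rho\circ g\le c$. The bad discs form a closed set in this space. If there are any, they have a largest rank $\beta$, and it is attained by finitely many of them. Remove the interiors of these finitely many discs. Let $P$ be the union of $K$ and the part of the new surface that lies in the other components of rank at least $\beta$. This set is compact, because points of rank $\beta$ are isolated among those of rank at least $\beta$. Apply Proposition~\ref{prop:push} with this $P$. If the approximation is close, then again $\rho\circ g>c$ on the whole boundary, $\rho \circ g > 0$ outside $\mathring K$, and every bad disc has rank less than $\beta$. A strictly decreasing sequence of ordinals is finite, so the claim follows by repeating this step.

Now let $M^0=M$, $f^0=f$ and $r_0=-1$. Suppose that $f^j$ is an embedding of an admissible surface $M^j$ and that $f^j(M^j\setminus X)$ misses $Y_{r_j}$. Choose a compact set $K_j\subset X$ so large that $f^j(M^j\setminus\mathring K_j)$ misses $Y_{r_j}$. We arrange that $K_0$ contains $Z$ and the set on which we wish to approximate, that $K_{j-1}\subset\mathring K_j$, and that the $K_j$ exhaust $X$. Choose $b>a>\max\{j,r_j\}$ with $\lvert f^j\rvert<a$ on $M^j$, let $\LL_j$ be given by Lemma~\ref{lem:labyrinth}, and put $r_{j+1}=b$.

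Take $\rho$ negative on $Y_{r_j}\cup\LL_j$ and positive on $f^j(M^j\setminus\mathring K_j)$, and take a positive $c>\max_{Y_b}\rho$. The claim gives $M^{j+1}$ and an embedding $f^{j+1}$, as close to $f^j$ on $K_j$ as we wish, with
\begin{gather*}
f^{j+1}(M^{j+1}\setminus X)\cap Y_{r_{j+1}}=\varnothing,\qquad f^{j+1}(M^{j+1})\cap\LL_j=\varnothing,\\
f^{j+1}(M^{j+1}\setminus\mathring K_j)\cap Y_{r_j}=\varnothing.
\end{gather*}

If the successive deformations are small enough, the $f^j$ converge locally uniformly on $X$ to an injective holomorphic immersion $F$, and the concatenated deformations give a homotopy from $f\rvert_X$ to $F$ that is fixed on $Z$. We can also ensure that, for all $j$,
\begin{equation}
\label{eq:limit}
F(K_{j+1}\setminus\mathring K_j)\cap Y_{r_j}=\varnothing,\qquad F(K_{j+1})\cap\LL_j=\varnothing.
\end{equation}
The first condition shows that $F$ is proper. Since $\LL_j\subset Y_{r_k}$ for $k>j$, the two conditions together show that $F(X)$ misses every $\LL_j$. The image of a divergent path in $X$ crosses all but finitely many of the disjoint shells containing the sets $\LL_j$, so it has infinite length. Thus $F$ is complete.
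\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:everystein} and \ref{cor:torus}]
In the second case of Corollary~\ref{cor:everystein} there are at most countably many discs, and the complement $M$ of the interior of one of them embeds into $\C$. So in both cases we have an embedding of $M$ into a chart of the target, and Theorem~\ref{thm:fixedstructure} applies.

In Corollary~\ref{cor:torus} we may assume, after a conformal map, that $X=\mathring M$ for a compact bordered surface $M\subset\C$. The given homotopy class contains a pair $(p,q)$ of rational functions without zeros or poles on $M$. It also contains $F_N(x)=(p(x)e^{Nx},q(x)e^{iNx})$. As $N\to\infty$, the map $N^{-1}(\log\lvert pe^{Nx}\rvert,\log\lvert qe^{iNx}\rvert)$ tends to $(\Re x,-\Im x)$ in $\CC^1$ near $M$. Hence $F_N$ is an embedding of $M$ for large $N$, and Theorem~\ref{thm:fixedstructure} applies.
\end{proof}

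\section{Main theorem}
\label{sec:main}

\noindent
The following elementary lemma allows us to extend an embedding over a handle without changing its homotopy class.

\begin{lemma}
\label{lem:paths}
Let $L\subset Y$ be compact and $\OO(Y)$-convex. Every path in $Y$ with endpoints outside $L$ is homotopic, with fixed endpoints, to a path in $Y\setminus L$.
\end{lemma}

\begin{proof}
Choose a strictly plurisubharmonic Morse exhaustion $\rho$ that is negative on $L$, is positive at the endpoints, and has $0$ as a regular value. Its critical points have index at most $2$, so those of $-\rho$ have index at least $2$. Thus $Y$ is obtained from $\{\rho\ge0\}$ by attaching handles of index at least $2$, and the path can be pushed into $\{\rho\ge0\}$.
\end{proof}

Theorem~\ref{thm:simplified} is contained in the case $S=\varnothing$ of our main result. By a \emph{diffeotopy} of $X$ we mean a smooth isotopy of diffeomorphisms starting at the identity.

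\begin{theorem}
\label{thm:main}
Let $X$ be an open Riemann surface and $Y$ be a connected Stein surface with a Riemannian metric $\mathfrak g$. Let $K\subset X$ be a compact $\OO(X)$-convex set and $S\subset X$ be a closed discrete set. Suppose that $f:X\to Y$ is continuous, that $f$ is a holomorphic embedding near $K$, and that $f\rvert_S$ is injective and proper. For every $\epsilon>0$ there are a smooth isotopy of embeddings $\Phi_t:X\to X$ and a continuous family of maps $f_t:\Phi_t(X)\to Y$, $t\in[0,1]$, with the following properties.
\begin{enumerate}
\item $\Phi_0=\id_X$ and $f_0=f$.
\item All the maps $\Phi_t$ are the identity on a fixed neighbourhood of $K\cup S$.
\item All the maps $f_t$ are holomorphic embeddings on a fixed neighbourhood of $K$.
\item $d(f_t,f)<\epsilon$ on $K$ and $f_t=f$ on $S$, for all $t$.
\item $f_1:\Phi_1(X)\to Y$ is a proper holomorphic embedding, complete with respect to $\mathfrak g$.
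\end{enumerate}
\end{theorem}

\begin{proof}
If $K$ is empty, we first deform $f$ to an embedding near a small closed disc in $X\setminus S$ and take that disc for $K$. Choose an $\OO(X)$-convex compact bordered Riemann surface $X_0$ with $K\subset\mathring X_0$ and $bX_0\cap S=\varnothing$, such that $f$ is an embedding of $X_0$.

We construct an exhaustion $X_0\Subset X_1\Subset\cdots$ of $X$ by smoothly bounded $\OO(X)$-convex compact domains with $bX_j\cap S=\varnothing$, diffeotopies $\phi_{j,t}$ of $X$, continuous maps $f^j:X\to Y$, compact sets $\LL_j\subset Y$, and numbers $r_j$ increasing to infinity. Writing $M_j=\phi_{j,1}(X_j)$, we require the following for all $j\ge0$.
\begin{enumerate}[(i)]
\item $\phi_{j,t}$ is the identity on a neighbourhood of $S$ independent of $t$, and $\phi_{j+1,t}=\phi_{j,t}$ on $X_j$.
\item $M_j$ is a compact bordered Riemann surface, $f^j$ is an embedding of $M_j$, and $f^j=f$ on $S$.
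\item $f^j(bM_j)$ and $f(S\setminus X_j)$ miss $Y_{r_j}$.
\item $f^j$ is joined to $f^{j+1}$ by a homotopy, fixed on $S$, of maps that are holomorphic near $M_j$ and $\epsilon_j$-close to $f^j$ on $M_j$. Here $\epsilon_j>0$ may be chosen arbitrarily once $f^j$ is given.
\item $\LL_j$ is given by Lemma~\ref{lem:labyrinth} for a shell with radii $a>r_j$ and $b=r_{j+1}$, and
\[ f^{j+1}(M_{j+1}\setminus\mathring M_j)\cap Y_{r_j}=\varnothing,\qquad f^{j+1}(M_{j+1})\cap\LL_j=\varnothing. \]
\end{enumerate}

Assume that this has been done. Define $\Phi_t=\phi_{j,t}$ on $X_j$. By (i), this is a smooth isotopy of embeddings with $\Phi_1(X)=\bigcup_jM_j$. We shall take $\phi_{0,t}=\id_X$, so (2) holds. Running the $j$th homotopy in (iv) during the time interval $[1-2^{-j},1-2^{-j-1}]$ defines $f_t:X\to Y$ for $t<1$. If the $\epsilon_j$ decrease fast enough, then as $t\to1$ these maps converge, uniformly on each $M_j$, to an injective holomorphic immersion $f_1$, and (3) and (4) hold. Restricting $f_t$ to $\Phi_t(X)$ gives the required continuous family. For small $\epsilon_j$ the conditions in (v) pass to the limit, so $f_1$ satisfies \eqref{eq:limit} with $M_j$ in place of $K_j$. As before, $f_1$ is proper and complete.

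We start the induction with $\phi_{0,t}=\id_X$, $f^0=f$ and $r_0=-1$. Suppose that $X_j$, $\phi_{j,t}$, $f^j$ and $r_j$ have been constructed. Each homotopy below is defined near a compact set and is fixed at the points of $S$ in that set. We extend it to $X$ by a cutoff in the time variable, supported in a neighbourhood that contains no further points of $S$.

\emph{The obstacle.} The set $f(S)$ is closed and discrete. We can thus choose $b>a>\max\{j,r_j\}$ such that $\lvert f^j\rvert<a$ on $M_j$ and the shell $\{a\le\lvert y\rvert\le b\}$ misses $f(S)$. Let $\LL_j$ be given by Lemma~\ref{lem:labyrinth}, and put $r_{j+1}=b$ and $L=Y_{r_j}\cup\LL_j$. This set is $\OO(Y)$-convex, and by (iii) it misses $f^j(bM_j)$ and $f(S\setminus X_j)$.

\emph{The topology.} Choose a connected $X_{j+1}$ whose interior contains $X_j$, the finite set $S\cap f^{-1}(Y_b)$, and the $j$th member of a fixed exhaustion of $X$. Put $Z=S\cap X_{j+1}$. Every component of $X_{j+1}\setminus\mathring X_j$ meets $bX_j$, by connectedness, and meets $bX_{j+1}$, since $X_j$ is $\OO(X)$-convex. Hence $X_{j+1}$ is a regular neighbourhood of the union of $X_j$ and finitely many disjoint arcs, which have both ends on $bX_j$ and avoid $S$. Add further disjoint arcs joining $bX_j$ to the points of $Z\setminus X_j$. Then $X_{j+1}$ is still a regular neighbourhood of the union. Let $\Gamma$ be the image of all these arcs under $\phi_{j,1}$. It is attached to $M_j$, and its free ends are the points of $Z\setminus M_j$.

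\emph{Extension over the arcs.} We first arrange that $f^j(M_j)$ misses the finite set $f(Z\setminus M_j)$. Let $h$ be holomorphic near $M_j$ and vanish precisely on $Z\cap M_j$. In formula \eqref{eq:spray} for $f^j$, substitute $h(x)t$ for $t$. For generic small $t\in\C^2$ the resulting embedding has the required property, by transversality and the injectivity of $f\rvert_S$.

The endpoints of the arcs in $\Gamma$ are mapped outside $L$. By Lemma~\ref{lem:paths} and general position, we can deform $f^j$, keeping it fixed near $M_j$ and on $S$, so that it is an injective immersion of $M_j\cup\Gamma$ and maps $\Gamma$ outside $L$. By (A), a further small deformation, fixed on $Z$, makes it an injective holomorphic immersion near $M_j\cup\Gamma$. Call the resulting map $g$. Let $M_{j+1}$ be a regular neighbourhood of $M_j\cup\Gamma$ with real analytic boundary, contained in the interior of $\phi_{j,1}(X_{j+1})$. We take it so thin that $g$ is an embedding of $M_{j+1}$ and
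\[ g(M_{j+1}\setminus\mathring M_j)\cap L=\varnothing. \]

The region between $\phi_{j,1}^{-1}(M_{j+1})$ and $bX_{j+1}$ is a union of annuli that miss $X_j\cup S$. So there is a diffeotopy $\sigma_t$ of $X$, equal to the identity near $X_j\cup S$, with $\sigma_1(X_{j+1})=\phi_{j,1}^{-1}(M_{j+1})$. The diffeotopy $\phi_{j+1,t}=\phi_{j,t}\circ\sigma_t$ satisfies (i) and $\phi_{j+1,1}(X_{j+1})=M_{j+1}$.

\emph{Moving the boundary.} Choose a smooth strictly plurisubharmonic exhaustion $\rho$ of $Y$ that is negative on $L$ and positive on $g(M_{j+1}\setminus\mathring M_j)$, and choose a positive $c>\max_{Y_b}\rho$. Apply Proposition~\ref{prop:push} to the embedding $g$ of $M_{j+1}$, with $P=M_j\cup Z$, and let $f^{j+1}$ be the result. It maps $bM_{j+1}$ outside $Y_b$ and maps $M_{j+1}\setminus\mathring M_j$ outside $L$. If all the deformations were small enough on $M_j$, then (iv) holds and $\lvert f^{j+1}\rvert<a$ on $M_j$. This gives (v). Conditions (ii) and (iii) hold for $j+1$ by construction and by the choice of $X_{j+1}$. The induction is complete.
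\end{proof}

\end{document}
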